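\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\rmap}{\longrightarrow}
\newcommand{\de}[1]{{#1}_{\mathrm{def}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mul}{Mul}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rot}{rot}

\begin{document}

\title[Deformations of Lie brackets: rigidity]{Deformations of Lie brackets: rigidity and infinitesimal rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

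\begin{abstract}
We prove that the Lie algebroid of a proper groupoid over a compact manifold is rigid as soon as its second deformation cohomology vanishes. We also prove that, without properness, this fails already for a real-analytic foliation of a compact manifold.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the following question: if a Lie algebroid $A$ over a compact manifold has no non-trivial infinitesimal deformations, must it be rigid? For finite dimensional Lie algebras the answer is yes, by a theorem of Nijenhuis and Richardson \cite{NR}. For Lie algebroids the space of brackets is infinite dimensional, and the implicit function theorem on which their proof rests is not available.

Infinitesimal deformations are classified by the degree two part of the deformation cohomology $\de{H}^*(A)$ of Crainic and Moerdijk \cite{CM}. Their rigidity theorem \cite[Theorem 2]{CM} says that a family $(A_t)$ over a compact manifold is trivial if and only if its deformation cocycles $c_t$ have primitives depending smoothly on $t$. This is a condition on the whole family. One would like to replace it by the single condition $\de{H}^2(A_0)=0$.

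We prove that this can be done whenever $A_0$ is the Lie algebroid of a proper groupoid. In that case $\de{H}^2(A_0)=0$ implies that every deformation of $A_0$ is trivial for small $t$, and also that every bracket close to that of $A_0$ is isomorphic to it (Theorem \ref{thm-proper}). Nothing is assumed about the rank of the anchor or the topology of the $s$-fibers. When the $s$-fibers have vanishing first cohomology, we obtain a necessary and sufficient condition for all deformations to be trivial near $t=0$ (Corollary \ref{cor-iff}).

We then prove that the answer to the general question is negative. There is a real-analytic foliation $\F$ of a compact manifold, with $\de{H}^2(\F)=H^1(\F;\nu)=0$, which has a smooth deformation containing uncountably many pairwise non-homeomorphic foliations arbitrarily close to $\F$ (Theorem \ref{thm-foliation}). It is the suspension of an action of a finitely presented group $\Gamma$ on a compact manifold $T$ which satisfies $H^1(\Gamma;\X(T))=0$ and is not locally rigid (Theorem \ref{thm-action}). The question whether this vanishing implies local rigidity goes back to Zimmer; see the introduction of \cite{Fi}. For general finitely presented groups, it does not. In particular, the tameness assumptions in the rigidity theorems of Hamilton for foliations \cite{Ham1} and of Fisher for actions \cite{Fi} cannot be replaced by the vanishing of cohomology.

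The closest earlier results are the following. Arias Abad and Sch\"atz \cite{AS} proved the conjecture of \cite{CM} that $\de{H}^2(A)=0$ if $A$ has a proper integration with $2$-connected $s$-fibers. Compact Lie groupoids are rigid under deformations \cite{CMS,dHF2}, but a deformation of the algebroid need not come from a deformation of the groupoid. For compact Hausdorff foliations, Theorem \ref{thm-proper} is known from the work of Hamilton \cite{Ham1}, Epstein and Rosenberg \cite{ER}, and del Hoyo and Fernandes \cite{dHF}. M\u{a}rcu\c{t} \cite{Mar} proved rigidity around compact Poisson submanifolds for Poisson structures integrated by Hausdorff groupoids whose $s$-fibers are compact and have vanishing second cohomology. If the $s$-fibers have no cohomology in degrees one and two, Theorem \ref{thm-proper} is close to his theorem for the linear Poisson structure on the dual of $A$. We follow him in combining Hodge theory on the $s$-fibers with a Nash-Moser iteration. The new difficulty is that, for general $s$-fibers, one must also divide by the anchor at its singular points, losing only a bounded number of derivatives (Lemma \ref{lem-division}).

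The counterexample borrows two ideas. One is to encode polynomial equations in the relations of a group, as in the universality theorems of Kapovich and Millson \cite{KM}, which go back to von Staudt and Mn\"ev. The other is the vanishing of cohomology for isometric actions of Kazhdan groups, due to Lubotzky and Zimmer \cite{LZ}, and used by Geudens and Zeiser \cite{GZ} to construct infinitesimally rigid foliations by suspension.

\section{The deformation complex and rigidity}
\label{sec-criterion}

In this section we fix the notation, and we reduce rigidity to a linear estimate. Manifolds have no boundary, Lie groupoids are Hausdorff, and an isomorphism of Lie algebroids may cover any diffeomorphism of the base.

\subsection{The deformation complex}
We recall what we need from \cite{CM}. Let $A$ be a Lie algebroid over a compact manifold $M$. The space $\de{C}^n(A)$ of antisymmetric multiderivations of $\Gamma(A)$ in $n$ arguments is the space of sections of a vector bundle over $M$. The Gerstenhaber bracket on these spaces is a bilinear differential operator of order one. Lie algebroid brackets on the vector bundle $A$ are the elements $m'\in\de{C}^2(A)$ with $[m',m']=0$. If $m$ is the given bracket, the differential is $\delta=[m,-]$. Hence $m+u$ is a bracket if and only if
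\begin{equation}\label{MC}
\delta u=-\tfrac12[u,u].
\end{equation}
Equivalently \cite[2.5]{CM}, $\de{C}^n(A)$ is the space of derivations of degree $n-1$ of the algebra $C^*(A)=\Gamma(\Lambda^*A^\vee)$. In this description $\delta$ is the commutator with the De Rham differential of $A$, up to signs which play no role here.

We write $\|\cdot\|_k$ for $C^k$-norms. The letters $C$, $C_k$ denote constants which may change from line to line.

\begin{definition}
We call $A$ \emph{rigid} if there are $N$ and $\varepsilon>0$ such that every bracket $m'$ with $\|m'-m\|_N<\varepsilon$ defines a Lie algebroid isomorphic to $A$. We call $A$ \emph{deformation-rigid} if every deformation of $A$ over an open interval is trivial over some neighborhood of $0$.
\end{definition}

\subsection{Smoothing operators and flows}
We use three standard facts about sections of vector bundles over compact manifolds; see \cite[Part II]{Ham2} and \cite[Section 3]{Mar}. The first is the interpolation inequality
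\[ \|w\|_j\le C_k\|w\|_0^{1-j/k}\|w\|_k^{j/k}\qquad (j\le k).\]
The second is the existence of linear smoothing operators $S_\theta$, $\theta\geq 1$, with
\[ \|S_\theta w\|_k\le C_k\theta^{k-j}\|w\|_j,\qquad \|w-S_\theta w\|_j\le C_k\theta^{j-k}\|w\|_k\qquad (j\le k).\]
The third concerns the flow $\Phi^s_D$ of a derivation $D\in\de{C}^1(A)$. This is a one-parameter group of vector bundle automorphisms, which we normalize so that $\frac{d}{ds}(\Phi_D^s)^*w=(\Phi_D^s)^*[D,w]$ for all cochains $w$. If $\|D\|_1$ is smaller than a fixed constant, then
\begin{equation}\label{flow}
\|(\Phi_D^s)^*w\|_k\le C_k\big(\|w\|_k+\|w\|_0\|D\|_{k+1}\big)\qquad(0\le s\le1).
\end{equation}
This is the usual estimate for the pull-back of a multivector field by a flow, since cochains are linear multivector fields on $A^\vee$ \cite[4.9]{CM}.

\subsection{A criterion for rigidity}
The next proposition is a variant of the usual Nash-Moser argument. Its second hypothesis involves only the $C^0$-norm on the left hand side, and this is important for our application.

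\begin{proposition}\label{prop-criterion}
Assume that there are a linear map $h:\de{C}^2(A)\to\de{C}^1(A)$ and an integer $r\geq 0$ such that
\begin{equation}\label{hyp}
\|hu\|_k\le C_k\|u\|_{k+r}\quad(k\ge0),\qquad \|u-\delta hu\|_0\le C\|\delta u\|_r
\end{equation}
for all $u$. Then $A$ is rigid and deformation-rigid.
\end{proposition}

\begin{proof}
We let all cochains depend smoothly on a parameter $\tau\in S^1$, and we take norms and smoothing operators over $M\times S^1$. The map $h$ is continuous, so it commutes with $\partial/\partial\tau$, and (\ref{hyp}) remains valid. We will find $N$ and $\varepsilon$ such that any loop of brackets $m+u_0$ with $\|u_0\|_N<\varepsilon$ satisfies $\Psi^*(m+u_0)=m$ for some smooth loop $\Psi$ of vector bundle automorphisms. For constant loops this gives rigidity. For a deformation $(m_t)$, we apply it to the loop $m_{\lambda\sin\tau}$ with $\lambda>0$ small. Then $\Psi_{\arcsin(t/\lambda)}\Psi_0^{-1}$ trivializes the deformation for $|t|<\lambda$.

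We first describe one step. Put $e=r+2$. Let $m+u$ be a loop of brackets with $\|u\|_e$ small, let $\theta\ge1$, and set $D=S_\theta hu$. For $j\geq 0$ and $k\ge e$ we have
\begin{gather*}
\|D\|_j\le C_j\|u\|_{j+r},\qquad \|D\|_{k+1}\le C_k\theta^{e}\|u\|_k,\\
\|hu-D\|_1\le C_k\theta^{e-k}\|u\|_k.
\end{gather*}
Define $u'$ by $m+u'=(\Phi^1_D)^*(m+u)$. Since $[D,m]=-\delta D$,
\begin{align*}
u'&=(\Phi_D^1)^*u-\int_0^1(\Phi^s_D)^*\delta D\,ds\\
&=(u-\delta hu)+\delta(hu-D)+\int_0^1(\Phi_D^s)^*[D,\,u-(1-s)\delta D]\,ds .
\end{align*}
By (\ref{MC}) and (\ref{hyp}), $\|u-\delta hu\|_0\le C\|u\|_e^2$. Applying (\ref{flow}) to the two expressions for $u'$, we get, for $k\ge e$,
\begin{equation}\label{step}
\|u'\|_k\le C_k\theta^e\|u\|_k,\qquad \|u'\|_0\le C\|u\|_e^2+C_k\theta^{e-k}\|u\|_k .
\end{equation}

Now take $N=8e(3e+1)$, $\theta_0$ large, $\theta_{n+1}=\theta_n^{3/2}$ and $\varepsilon=\theta_0^{-1}$. Construct $D_n$ and $u_{n+1}$ from $u_n$ by the step above, with $\theta=\theta_n$. We claim that
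\[ \|u_n\|_0\le\theta_n^{-1},\qquad \|u_n\|_N\le\theta_n^{3e}.\]
This holds for $n=0$. If it holds for $n$, interpolation gives $\|u_n\|_e\le C\theta_n^{-7/8}$, so the step can be performed. Then (\ref{step}) with $k=N$ gives
\[ \|u_{n+1}\|_0\le C\theta_n^{-7/4}+C\theta_n^{4e-N}\le\theta_{n+1}^{-1},\qquad \|u_{n+1}\|_N\le C\theta_n^{4e}\le\theta_{n+1}^{3e},\]
provided $\theta_0$ is large enough. This proves the claim.

Fix any $k\ge e$. By (\ref{step}), each step multiplies the quantity $\theta_n^{-3e}\|u_n\|_k$ by at most $C_k\theta_n^{-e/2}$, so this quantity is bounded in $n$. Interpolating between $0$ and a large $k$, we obtain $\|u_n\|_j\le C_j\theta_n^{-1/2}$ for every $j$. The same bounds follow for $D_n$, so all norms of $D_n$ decay faster than any power of $2^{-n}$.

Run $-D_n$ during the time interval $[1-2^{-n},1-2^{-n-1}]$, multiplied by a rescaled bump function of integral one. This defines a time dependent derivation which is smooth on all of $[0,1]$. Its flow at time $1-2^{-n}$ is the inverse of $\Psi^{(n)}=\Phi^1_{D_0}\circ\dots\circ\Phi^1_{D_{n-1}}$. Hence $\Psi^{(n)}$ converges in the $C^\infty$-topology to a loop of automorphisms $\Psi$. Passing to the limit in $(\Psi^{(n)})^*(m+u_0)=m+u_n$ gives $\Psi^*(m+u_0)=m$.
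\end{proof}

\section{Lie algebroids of proper groupoids}
\label{sec-proper}

In this section we prove the following theorem, by establishing (\ref{hyp}) near each orbit. Note that a proper groupoid over a compact manifold is compact.

\begin{theorem}\label{thm-proper}
Let $A$ be the Lie algebroid of a proper Lie groupoid $\G$ over a compact manifold. If $\de{H}^2(A)=0$, then $A$ is rigid and deformation-rigid.
\end{theorem}

\subsection{The local model}
For $x\in M$, let $K=\G_x$ be the isotropy group, $\kk$ its Lie algebra, $P=s^{-1}(x)$ the $s$-fiber, and $V$ the normal space to the orbit. Thus $K$ is a compact group, acting freely on the compact manifold $P$ and linearly on $V$. We choose invariant metrics on $P$ and $V$. By the linearization theorem of Weinstein and Zung (see \cite{CS}), $x$ has an invariant open neighborhood $U$ over which $\G$ is isomorphic to $(P\times P\times V)/K\rightrightarrows(P\times V)/K$. (Here we identify a ball in $V$ with $V$.) In particular,
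\[ U=(P\times V)/K,\qquad A|_U=(TP\times V)/K .\]

Let $C^*_c\subset\de{C}^*(A)$ be the subcomplex of cochains with compact support in $U$. The differential $\delta$ commutes with multiplication by $\G$-invariant functions. Radial functions on the spaces $V$ provide invariant cut-off functions and partitions of unity. Hence $\de{H}^2(A)=0$ if and only if $H^2(C_c^*)=0$ for every local model.

Let $\Omega^*$ be the algebra of forms on $P$ depending smoothly on a parameter $v\in V$, with the differential $d$ along $P$. Then $C^*(A|_U)=(\Omega^*)^K$. Let $W^n$ be the space of compactly supported $K$-invariant derivations of $\Omega^*$ of degree $n-1$, with differential $\delta=[d,-]$. There is a sequence of complexes
\begin{equation}\label{ses}
0\rmap(\Omega_c^{n-1}\otimes\kk)^K\stackrel{j}{\rmap}W^n\stackrel{q}{\rmap}C_c^n\rmap0 .
\end{equation}
Here $q$ is the restriction to invariant forms, and $j(\alpha\otimes z)=\alpha\wedge L_z$, where $L_z$ is the Lie derivative for the diagonal action on $P\times V$.

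In each degree, (\ref{ses}) comes from an exact sequence of vector bundles over $U$. Indeed, over an open set $U'\subset U$ where the principal bundle $P\times V\to U$ is trivial, the vector bundle $TP\times V$ becomes $K\times A|_{U'}$. An invariant derivation is then uniquely the sum of a derivation of $C^*(A|_{U'})$ and an invariant form-valued vector field along $K$.

We have a direct sum of complexes $W=W_P\oplus W_V$, and we write $w=w_P+w_V$ accordingly. The summand $W_P$ consists of the derivations which vanish on $C^\infty(V)$. The summand $W_V$ consists of those of the form $\sum\xi^l\wedge\partial/\partial v_l$, so that $W_V^n=(\Omega^{n-1}_c\otimes V)^K$, with differential $d$. The $V$-component of $j$ is the infinitesimal action:
\[ (ja)_V=\mu(a),\qquad \mu(\alpha\otimes z)(v)=\alpha(v)\otimes (z\cdot v).\]

The complex $W_P$ is contractible, as in the case of tangent bundles \cite[4.2]{CM}. For a derivation $D\in W_P$ of degree $l$, define the derivation $\kappa D$ of degree $l-1$ by $\kappa D(f)=0$ and $\kappa D(df)=(-1)^lD(f)$ for $f\in\Omega^0$. Evaluating on $f$ and on $df$ shows that $\delta\kappa+\kappa\delta=\mathrm{id}$.

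Let $\Ha^n$ be the finite dimensional space of harmonic $n$-forms on $P$. Hodge theory on $P$, with $v$ as a parameter, gives $K$-equivariant operators on $\Omega^*$ with
\[ \mathrm{id}=\Pi+dG+Gd,\]
where $\Pi$ is the harmonic projection. The operators $\Pi$ and $G$ are $C^\infty(V)$-linear, so they commute with $\mu$ and preserve supports in the variable $v$. By the Sobolev inequalities they are \emph{tame}, meaning that they satisfy estimates like the first one in (\ref{hyp}).

The long exact sequence of (\ref{ses}) now becomes
\begin{equation}\label{les}
0\rmap\operatorname{Coker}(\mu_1)\rmap H^2(C_c^*)\rmap\operatorname{Ker}(\mu_2)\rmap0,
\end{equation}
where
\[ \mu_n:C_c^\infty(V,\Ha^n\otimes\kk)^K\rmap C_c^\infty(V,\Ha^n\otimes V)^K \]
is the restriction of $\mu$. So $\de{H}^2(A)=0$ means that, in every local model, $\mu_1$ is surjective and $\mu_2$ is injective. We have to make both statements quantitative.

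\subsection{Division by an infinitesimal action}
Let $K$ be a compact Lie group, $E$ a finite dimensional representation, and $Y$ a $K$-manifold. The infinitesimal action defines a map
\[ \mu_Y:C_c^\infty(Y,E\otimes\kk)^K\rmap\Gamma_c(E\otimes TY)^K .\]
By a \emph{scaled family} we mean a collection of pairs $(\xi_l,\theta_l)$, indexed by any set, where the $\xi_l$ are invariant sections supported in one compact set, $\theta_l\geq 1$, and $\|\xi_l\|_k\le C_k\theta_l^k$ for all $k$, with $C_k$ independent of $l$.

\begin{lemma}\label{lem-division}
Assume that $\mu_Y$ is surjective. Then for every scaled family $(\xi_l,\theta_l)$ in its target there is a scaled family $(a_l,\theta_l)$ with $\mu_Y(a_l)=\theta_l^{-1}\xi_l$.
\end{lemma}

\begin{proof}
By induction on the dimension and the number of components of $K$, we may assume the lemma for all proper closed subgroups. Surjectivity of $\mu_Y$ passes to invariant open subsets, by means of cut-off functions. So, by the slice theorem and an invariant partition of unity, we may assume that $Y=K\times_HS$, with $S$ a representation of a stabilizer $H$.

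Restriction to $S$ identifies $K$-invariant sections over $Y$ with $H$-invariant sections over $S$, with equivalent norms over compact sets. Choose an $H$-invariant complement $\mathfrak m$ of the Lie algebra of $H$ in $\kk$. Then $TY|_S=\mathfrak m\oplus TS$ and $\mu_Y=\mathrm{id}_{E\otimes\mathfrak m}\oplus\mu_S$. If $H\neq K$, the inductive hypothesis applies. This proves the lemma for all $K$-manifolds without fixed points, and leaves the case where $Y=V$ is a representation of $K$.

Write $V=V_0\oplus V_1$ and $v=(v_0,v_1)$, where $V_0=V^K$ and $V_1$ is an invariant complement. We regard $\xi_l$ as a function with values in $E\otimes V$. Choose a lattice $Z\subset V_0$ and $\psi\in C_c^\infty(V_0)$ with $\sum_{z\in Z}\psi(v_0-z)=1$. Choose an invariant $\beta\in C_c^\infty(V_1)$ which equals $1$ near $0$ and on the projections of all the supports of the $\xi_l$. Put
\[ \chi'(v)=\psi(v_0)\big(\beta(v_1)-\beta(2v_1)\big),\qquad\chi''(v)=\psi(v_0)\beta(v_1).\]
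Let $n_l$ be the integer with $2^{n_l}\le\theta_l<2^{n_l+1}$. For $0\le n\le n_l$ and $z\in Z$, define
\[ \xi_{l,n,z}(v)=\chi(v)\,\xi_l\big(2^{-n}(v+z)\big),\]
where $\chi=\chi'$ if $n<n_l$, and $\chi=\chi''$ if $n=n_l$. The pairs $(\xi_{l,n,z},2^{-n}\theta_l)$ form a scaled family. A telescoping sum shows that
\[ \xi_l(v)=\sum_{n,z}\xi_{l,n,z}(2^nv-z).\]

We claim that there is a scaled family $(a_{l,n,z},2^{-n}\theta_l)$ with
\[ \mu_V(a_{l,n,z})=2^n\theta_l^{-1}\xi_{l,n,z},\]
whose members with $n<n_l$ are supported in one compact subset of $V\setminus V_0$. For the indices with $n<n_l$, this is the lemma for $V\setminus V_0$, which has no fixed points. For the indices with $n=n_l$, the scales lie in $[1,2)$. The right hand sides then form a bounded, hence relatively compact, subset of the Fr\'echet space $C^\infty(V,E\otimes V)^K$. By a partition of unity, $C^\infty(V,E\otimes\kk)^K$ maps onto this space. A continuous linear surjection of Fr\'echet spaces lifts compact sets to compact sets. Multiplying the lifts by a fixed invariant cut-off function, equal to $1$ on the support of $\chi''$, proves the claim.

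We take $a_{l,n,z}=0$ whenever $\xi_{l,n,z}=0$, and we set
\[ a_l(v)=\sum_{n,z}a_{l,n,z}(2^nv-z).\]
These functions are invariant and are supported in one compact set. For $b\in\kk$ we have $b\cdot v=2^{-n}\,b\cdot(2^nv-z)$, and therefore $\mu_V(a_l)=\theta_l^{-1}\xi_l$. The derivatives of order $k$ of each summand are bounded by $C_k2^{nk}(2^{-n}\theta_l)^k=C_k\theta_l^k$.

It remains to note that the number of summands whose support contains a given $v$ is uniformly bounded. Indeed, either $n=n_l$, or $2^n|v_1|$ lies in a fixed compact subinterval of $(0,\infty)$. For each such $n$, the point $z$ lies within a fixed distance of $2^nv_0$. Hence $(a_l,\theta_l)$ is a scaled family.
\end{proof}

We return to the local model.

\begin{lemma}\label{lem-mu}
Let $Q\subset V$ be a closed ball centered at the origin.
\begin{enumerate}
\item[(i)] If $\mu_1$ is surjective, it has a tame linear right inverse $R$, defined on the sections supported in $Q$, with values supported in a fixed larger ball.
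\item[(ii)] If $\mu_2$ is injective, then for each $k$ there is a $k'$ such that $\|a\|_k\le C_k\|\mu_2(a)\|_{k'}$ for all $a$ supported in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose an invariant $\chi\in C_c^\infty(V)$ equal to $1$ on $Q$, and an open cube containing its support. Expand $\xi=\sum_lc_l(\xi)e_l$ in a Fourier series on this cube. Here $e_l$ is a sine or cosine of frequency $\omega_l$, times a basis vector of $\Ha^1\otimes V$. With $\theta_l=1+|\omega_l|$, we have $|c_l(\xi)|\le C_k\theta_l^{-k}\|\xi\|_k$ for all $k$.

Let $\xi_l$ be the average of $\chi e_l$ over $K$. Then $(\xi_l,\theta_l)$ is a scaled family, and $\xi=\sum c_l(\xi)\xi_l$ because $\xi=\chi\xi$ is invariant. Take $a_l$ from Lemma \ref{lem-division}, and put $R\xi=\sum_l c_l(\xi)\theta_la_l$. Then $\mu_1R\xi=\xi$ and $\|R\xi\|_k\le C_k\|\xi\|_{k+\dim V+2}$.

For (ii) we use Malgrange's theorem \cite[Chapter VI]{Mal}: a submodule of $C^\infty(\R^n,\R^p)$ generated by finitely many real-analytic maps is closed. Since $\mu$ is multiplication by a matrix of linear functions, the map $\mu:C^\infty(V,\Ha^2\otimes\kk)\to C^\infty(V,\Ha^2\otimes V)$ has closed image. By averaging, so does its restriction to the invariant functions. This restriction is injective, as one sees using cut-off functions. By the open mapping theorem its inverse is continuous on the image, which gives the estimate.
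\end{proof}

\subsection{Proof of Theorem \ref{thm-proper}}
We verify (\ref{hyp}). Using a finite invariant partition of unity, it suffices to construct $h$ on the cochains $u\in C_c^2$ of one local model which are supported over a fixed ball $Q$. By (\ref{les}), both parts of Lemma \ref{lem-mu} apply.

All expressions below depend linearly on $u$, and are supported over a fixed ball. We write $w\approx w'$ if each norm of $w-w'$ is bounded by a constant times some norm of $\delta u$. Continuous linear operators preserve this relation.

Let $\lambda:C^n_c\to W^n$ be vector bundle splittings of $q$. Define $a\in(\Omega_c^2\otimes\kk)^K$ by
\begin{equation}\label{def-a}
ja=\delta\lambda u-\lambda\delta u .
\end{equation}
Applying $\delta$ gives $j(da)=-\delta\lambda\delta u$, so $da\approx0$. Applying $\Pi$ to the $V$-component of (\ref{def-a}) gives $\mu_2(\Pi a)=-\Pi(\lambda\delta u)_V$, so $\Pi a\approx0$ by Lemma \ref{lem-mu}(ii). Hence $a\approx dGa$. The element $w=\lambda u-jGa$ of $W^2$ therefore satisfies
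\[ qw=u,\qquad\delta w=\lambda\delta u+j(a-dGa)\approx0 .\]

Next, put $b=R\Pi w_V$ and $w'=w-jb$. Since $db=0$ and $(jb)_V=\Pi w_V$, we have
\[ qw'=u,\qquad \delta w'\approx0,\qquad\Pi w'_V=0 .\]
It follows that $w'_P\approx\delta\kappa w'_P$ and $w'_V\approx dGw'_V$. So the cochain
\[ hu=q(\kappa w'_P+Gw'_V) \]
satisfies $u\approx\delta hu$. This gives the second estimate in (\ref{hyp}). The first one holds because $h$ is built from differential operators and the tame operators $\Pi$, $G$ and $R$. Proposition \ref{prop-criterion} completes the proof. \qed

\subsection{Consequences}
First, for algebroids of proper groupoids, no smoothness in $t$ has to be assumed once the cohomology groups vanish.

\begin{corollary}
Let $(A_t)_{t\in I}$ be a family of Lie algebroids over a compact manifold, with $I$ an open interval. If each $A_t$ is the algebroid of a proper groupoid and satisfies $\de{H}^2(A_t)=0$, then the family is trivial.
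\end{corollary}

\begin{proof}
By Theorem \ref{thm-proper} the family is trivial near each $t$, so its cocycles $c_t$ have smooth primitives locally on $I$. Glue these with a partition of unity on $I$, and apply \cite[Theorem 2]{CM}.
\end{proof}

Next, we call $x\in M$ \emph{principal} if $\G_x$ acts trivially on the normal space to the orbit. We write $\mathfrak g_x$ for the Lie algebra of $\G_x$.

\begin{corollary}\label{cor-iff}
Let $A$ be the Lie algebroid of a compact groupoid $\G$ whose $s$-fibers have vanishing first De Rham cohomology. The following are equivalent:
\begin{enumerate}
\item[(i)] $\de{H}^2(A)=0$.
\item[(ii)] $A$ is deformation-rigid.
\item[(iii)] $\big(H^2(s^{-1}(x))\otimes\mathfrak g_x\big)^{\G_x}=0$ for every principal point $x$.
\end{enumerate}
If they hold, $A$ is also rigid.
\end{corollary}

\begin{proof}
Theorem \ref{thm-proper} shows that (i) implies (ii) and rigidity.

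Assume (iii). In a local model we have $\Ha^1=0$, so $\mu_1$ is surjective. A point $[p,v]$ has $s$-fiber $P$ and isotropy group $K_v$. By the principal orbit theorem, it is principal for a dense set of $v$. If $\mu_2(a)=0$, then $a(v)\in(\Ha^2\otimes\kk_v)^{K_v}$ for all $v$, and hence $a=0$. Now (i) follows from (\ref{les}).

Finally, assume that (iii) fails. Then there is a local model in which $K$ acts trivially on $V$, and a non-zero $\omega\in(\Ha^2\otimes\kk)^K$. The identity component of $K$ acts trivially on $\Ha^2$, so $\omega$ takes values in the center $\zz$ of $\kk$. For $z\in\zz$ the form $\iota_z\omega$ is closed, so it equals $df(z)$, where $f(z)=G\iota_z\omega$. Let $\vartheta$ be the $\zz$-component of a principal connection on $P$. Then $\omega'=\omega+d(f(\vartheta))$ is invariant, and $\iota_z\omega'=0$ for all $z\in\zz$.

Choose a non-zero $\chi\in C_c^\infty(V)$, write $\chi\omega'=\sum\alpha^l\otimes z_l$ in a basis of $\zz$, and put $D=\sum\alpha^l\wedge\iota_{z_l}\in W^2$. Then $D^2=0$ and $[d,D]=j(\chi\omega')$. So $d+tD$ has square zero on invariant forms, and it defines a deformation of $A$. The class of this deformation in $H^2(C^*_c)$ is sent by (\ref{les}) to $\pm\chi\omega\ne0$. It is also non-zero in $\de{H}^2(A)$, since a global primitive could be cut off. By \cite[Proposition 2]{CM}, (ii) fails.
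\end{proof}

Condition (iii) holds if the $s$-fibers are $2$-connected, as in the conjecture of \cite{CM}. It also holds, whatever the second cohomology of the $s$-fibers, if the principal isotropy Lie algebras have trivial center.

\section{Infinitesimal rigidity without rigidity}
\label{sec-counter}

In this section we show that properness cannot be omitted from Theorem \ref{thm-proper}. We first find a system of functional equations whose zero solution can be deformed, although the linearized system has no non-zero solution. We then turn this system into a group action, and the action into a foliation.

\subsection{A system of functional equations}
Let $\varphi$ be the analytic diffeomorphism of $\R/2\pi\mathbb Z$ for which $(\cos\varphi(x),\sin\varphi(x))$ is a positive multiple of $(\cos x,2\sin x)$. Thus $\tan\varphi(x)=2\tan x$. It preserves the two arcs which make up $\{\cos x\neq0\}$. On each arc, the iterates $\varphi^{-n}(x)$ converge to the zero of $\sin x$. Hence a continuous $\varphi$-invariant function on such an arc is constant.

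Let $B=(\R/2\pi\mathbb Z)^2$, with coordinates $(x,y)$, and put $\varphi_1=\varphi\times\mathrm{id}$, $\varphi_2=\mathrm{id}\times\varphi$. We consider the following system for five functions $f,p,u,v,w\in C^\infty(B)$:
\begin{gather}
f\circ\varphi_1=f,\qquad f\circ\varphi_2=f\cos^2y,\qquad p\circ\varphi_1=p,\label{S1}\\
(1-\sin^2x\,\sin^2y)^{12}\,(u\circ\varphi_1)=u\cos^{20}x,\label{S2}\\
u+p^2-f=v\sin x,\qquad u-p=w\sin(x-y).\label{S3}
\end{gather}
Its linearization at the zero solution is obtained by deleting the term $p^2$. The idea is that the linearized equations force $p$ to be an unbounded multiple of $f$, whereas the term $p^2$ allows a solution with $0\le p\le\sqrt f$.

\begin{proposition}\label{prop-system}
The linearization of (\ref{S1})--(\ref{S3}) at zero has only the zero solution. The system itself has a smooth family of solutions $(f_t,p_t,u_t,v_t,w_t)$, $|t|<1$, which vanishes at $t=0$, and such that $f_t(B)=[0,e^{-1/t^2}]$ for $t\ne0$.
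\end{proposition}

\begin{proof}
Consider the even entire function
\[ E(z)=\prod_{n\ge1}(1+4^{-n}z^2),\]
which satisfies $E(0)=1$ and $E(2z)=(1+z^2)E(z)$. On the set $B^\circ=\{\cos x\cos y\ne0\}$, put
\[ J(x,y)=\frac{E(\tan x)^2}{E(\tan x\cos y)^{12}},\qquad g(y)=\frac1{J(y,y)}=\frac{E(\sin y)^{12}}{E(\tan y)^2}.\]
The function $J$ is positive and solves (\ref{S2}) on $B^\circ$. It is $\pi$-periodic in each variable, and it equals $1$ where $\sin x=0$.

Take a solution of the linearized system. By (\ref{S1}), $f$ and $p$ depend only on $y$, and $f(y)E(\tan y)$ is $\varphi$-invariant. So $f=c/E(\tan y)$ on each arc of $\{\cos y\ne0\}$, for a constant $c$ depending on the arc. By (\ref{S2}), $u/J$ is $\varphi_1$-invariant on $B^\circ$. By the linearization of (\ref{S3}), it equals $f$ where $\sin x=0$. Hence $u=fJ$ on $B^\circ$, and
\[ u(y,y)=c\,E(\tan y)\,E(\sin y)^{-12}.\]
This is unbounded unless $c=0$. Therefore $f=u=0$. Then $p(y)=u(y,y)=0$, and $v=w=0$.

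We now solve the full system. Put $\Delta=|t\cos x\cos y|$. On the subset $\{\Delta\neq0\}$ of $(-1,1)\times B$, define
\[ f=\frac{e^{-1/t^2}}{E(\tan y)},\qquad p=\frac{2f}{g+\sqrt{g^2+4f}},\qquad u=g\,p\,J .\]
Then $p^2+gp=f$, so $0<p\le\sqrt f$. We claim that $u$, extended by zero, is smooth on $(-1,1)\times B$. It suffices to show that each derivative of $u$ is $O(\Delta^N)$ for every $N$.

Call a positive smooth function $a$ on $\{\Delta\ne0\}$ \emph{moderate} if each quotient $\partial^\alpha a/a$ is $O(\Delta^{-N})$, for some $N$ depending on $\alpha$. Sums, products and real powers of moderate functions are moderate, and so is $e^{-1/t^2}$. All derivatives of positive order of $\log E$ are bounded on $\R$, as one sees by differentiating the series $\sum\log(1+4^{-n}z^2)$ termwise. Hence $E(\tan x)$, $E(\tan y)$, $E(\sin y)$ and $E(\tan x\cos y)$ are moderate. So $u$ is moderate, and we only have to show that $u$ itself is $O(\Delta^N)$ for every $N$.

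Put $\ell(z)=\max(0,\log_2|z|)$. The term $\log_2(1+4^{-n}z^2)$ differs from $2\max(0,\ell(z)-n)$ by $O(4^{-|n-\ell(z)|})$. Summing over $n$ gives
\[ \log_2E(z)=\ell(z)^2+O(1+\ell(z)).\]
Let $Y=\ell(\tan y)$ and $Z=\ell(\tan x\cos y)$. Then $\ell(\tan x)\le Y+Z+1$. From $u\le g\sqrt f\,J$ we obtain
\begin{align*}
\log_2\big(e^{1/(2t^2)}u\big)&\le2(Y+Z)^2-\tfrac52Y^2-12Z^2+O(1+Y+Z)\\
&=-\tfrac12(Y-4Z)^2-2Z^2+O(1+Y+Z).
\end{align*}
The quadratic form on the right is negative definite, while $-\log_2|\cos x\cos y|\le2Y+Z+2$. Hence $u\le C_Ne^{-1/(2t^2)}|\cos x\cos y|^N$ for every $N$, and the claim follows.

The functions $p$ and $f$ do not depend on $x$, and we set them equal to zero where $t\cos y=0$. They are then smooth, because $p(y)=u(y,y)$ and $f(y)=u(0,y)+p(y)^2$. Equations (\ref{S1}) and (\ref{S2}) hold on a dense set, hence everywhere. The function $u+p^2-f$ vanishes where $\sin x=0$, and $u-p$ vanishes where $\sin(x-y)=0$. By Hadamard's lemma, (\ref{S3}) defines $v$ and $w$ as smooth functions of $(t,x,y)$. All five functions vanish at $t=0$, and the range of $f_t$ is as stated.
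\end{proof}

\subsection{From equations to relations}
\label{sub-relations}
We first break the system into elementary steps. Replace the coefficients $\cos x,\sin x,\cos y,\sin y$ by new unknowns $c_1,s_1,c_2,s_2$, subject to $c_\nu^2+s_\nu^2=1$ $(\nu=1,2)$ and to
\begin{equation}\label{coeff}
s_1\cos x=c_1\sin x,\qquad s_2\cos y=c_2\sin y .
\end{equation}
Introduce a further unknown for each intermediate expression, and for the constants $1$ and $2=1+1$. We obtain a finite system $\Sigma$ in which every equation other than (\ref{coeff}) has one of the forms
\begin{equation}\label{elementary}
a=1,\qquad a+b=c,\qquad ab=c,\qquad b=a\circ\varphi_\nu,
\end{equation}
where $a,b,c$ are unknowns.

Take $(c_1,s_1,c_2,s_2)=(\cos x,\sin x,\cos y,\sin y)$. Proposition \ref{prop-system} then gives a smooth family of solutions of $\Sigma$, and we write $a_t$ for the value of the unknown $a$. Each $a_0$ is a trigonometric polynomial. The linearization of $\Sigma$ at the solution $(a_0)$ has only the zero solution. Indeed, the equations for $c_\nu,s_\nu$ force their variations to vanish. The variations of $f,p,u,v,w$ then vanish by Proposition \ref{prop-system}, and these determine the remaining ones.

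Let $\Sp(1)\subset\mathbb H$ be the group of unit quaternions. Let
\[ \mathcal A=C^\infty(B,\Sp(1))\rtimes\operatorname{Diff}(B),\qquad\mathfrak a=C^\infty(B,\operatorname{Im}\mathbb H)\oplus\X(B) \]
be the automorphism group of the trivial $\Sp(1)$-bundle over $B$, and its Lie algebra. In $\mathcal A$ we have $\psi^{-1}\alpha\psi=\alpha\circ\psi$, for a diffeomorphism $\psi$ and a map $\alpha:B\to\Sp(1)$.

Let $F\subset\Sp(1)$ be the binary tetrahedral group, of order $24$. It contains $-1,\qi,\qj,\qk$ and $\sigma=\frac12(1+\qi+\qj+\qk)$. Write $\alpha'=\sigma\alpha\sigma^{-1}$, so that $\qi'=\qj$ and $\qj'=\qk$. Put $\omega=e^{\qi\pi/6}$, and consider the two words
\[ \Mul(\alpha,\beta,\gamma)=\alpha\,\beta'\,\qk\,(\gamma'')^{-1},\qquad
\Add(\alpha,\beta,\gamma)=\omega\,\qj\,\alpha'\,\omega\,\beta'\,\omega^{-1}(\gamma')^{-1}.\]
For unit complex numbers $\alpha=\alpha_0+\alpha_1\qi$, $\beta=\beta_0+\beta_1\qi$, $\gamma=\gamma_0+\gamma_1\qi$, their values are
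\begin{align*}
\Mul(\alpha,\beta,\gamma)&=(\alpha_0+\alpha_1\qi)(\beta_0+\beta_1\qj)(\gamma_1+\gamma_0\qk),\\
\Add(\alpha,\beta,\gamma)&=\omega\qj\,(\alpha_0+\alpha_1\qj)(\beta_0+\beta_1\omega^2\qj)(\gamma_0-\gamma_1\qj).
\end{align*}
Using $\qj\omega=\omega^{-1}\qj$ and $\omega^3=\qi$, we find
\begin{equation}\label{real-parts}
\begin{aligned}
\re\Mul(\alpha,\beta,\gamma)&=\alpha_0\beta_0\gamma_1-\alpha_1\beta_1\gamma_0,\\
\re\Add(\alpha,\beta,\gamma)&=\tfrac{\sqrt3}2\,(\alpha_0\beta_0\gamma_1-\alpha_1\beta_0\gamma_0-\alpha_0\beta_1\gamma_0).
\end{aligned}
\end{equation}
The vanishing of a real part is a group relation: a unit quaternion $\eta$ satisfies $\eta^2+1=2\re(\eta)\,\eta$. So the equations $\eta^2=-1$ and $\re\eta=0$ are equivalent, and so are their linearizations at a solution.

We define a finitely presented group $\Gamma_1$ as follows. Its generators are the elements of $F$, symbols $\omega,X_1,X_2,\psi_1,\psi_2$, and a symbol $[a]$ for each unknown $a$ of $\Sigma$. Its relations are:
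\begin{enumerate}
\item[(R1)] The multiplication table of $F$.
\item[(R2)] The generators $\omega$, $X_\nu$ and $[a]$ commute with $\qi$, the $\psi_\nu$ commute with $F$, and $\omega^3=\qi$.
\item[(R3)] For each equation of $\Sigma$ of one of the forms (\ref{elementary}), respectively,
\begin{gather*}
[a]^2=\qi,\qquad\Add([a],[b],[c])^2=-1,\\
\Mul([a],[b],[c])^2=-1,\qquad[b]=\psi_\nu^{-1}[a]\psi_\nu .
\end{gather*}
For the equations (\ref{coeff}), $\Mul(X_\nu,[c_\nu],[s_\nu])^2=-1$.
\item[(R4)] $\Mul([2],X_\nu,\psi_\nu^{-1}X_\nu\psi_\nu)^2=-1$. Moreover, $\psi_1$ commutes with $X_2$, and $\psi_2$ commutes with $X_1$.
\end{enumerate}
Send the elements of $F$ and $\omega$ to the corresponding constant maps in $\mathcal A$, and send
\[ X_1\mapsto e^{\qi x},\qquad X_2\mapsto e^{\qi y},\qquad\psi_\nu\mapsto\varphi_\nu,\qquad[a]\mapsto\frac{1+a_t\qi}{\sqrt{1+a_t^2}}=e^{\qi\arctan a_t}.\]
By (\ref{real-parts}), all the relations hold. We obtain a smooth family of homomorphisms $r_t:\Gamma_1\to\mathcal A$.

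\begin{lemma}\label{lem-H1}
For the action of $\Gamma_1$ on $\mathfrak a$ defined by $r_0$, we have $H^1(\Gamma_1;\mathfrak a)=0$.
\end{lemma}

\begin{proof}
A cocycle is the same as a first order variation of the images of the generators which preserves the relations to first order. The coboundaries are the variations by conjugation. Take a cocycle. Since $F$ is finite, we may subtract a coboundary and assume that the elements of $F$ do not vary.

By (R2), each of $\omega$, $X_\nu$, $[a]$ now varies, to first order, among the maps from $B$ to the unit complex numbers. So the variation of $[a]$ corresponds to a variation $\dot a\in C^\infty(B)$ of $a_0$. Since $F$ fixes no non-zero vector of $\operatorname{Im}\mathbb H$, the variation of $\psi_\nu$ lies in $\X(B)$. Since $\omega^3=\qi$, the generator $\omega$ does not vary.

The variations of $X_1$ and $X_2$ are given by two real functions on $B$. They are therefore induced by conjugation with a vector field on $B$, which does not affect the constant maps. Subtracting this coboundary, we may assume that $X_1$ and $X_2$ do not vary either. By (R3), neither do $[1]$ and $[2]$.

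Write $(\tilde x,\tilde y)$ for the components of the varied diffeomorphism $\psi_1$. The relations (R4) say that, to first order,
\[ \cos x\sin\tilde x-2\sin x\cos\tilde x=0,\qquad\tilde y=y .\]
The derivative of the first expression with respect to $\tilde x$, at $\tilde x=\varphi(x)$, is a positive multiple of $\cos^2x+4\sin^2x$. Hence $\psi_1$ does not vary, and the same argument applies to $\psi_2$.

Finally, by (\ref{real-parts}), the relations (R3) now say that the functions $\dot a$ solve the linearization of $\Sigma$. So they all vanish, and the cocycle is zero.
\end{proof}

\subsection{Group actions}
Let $T=B\times S^7$, where $S^7\subset\mathbb H^2$ is the unit sphere. The group $\mathcal A$ acts on $T$: diffeomorphisms act on the first factor, and a map $\alpha:B\to\Sp(1)$ acts by $(b,z)\mapsto(b,z\,\alpha(b)^{-1})$. This action commutes with the action of $\Sp(2)$ on $S^7$ from the left.

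The latter action is transitive. The stabilizer of a point is a copy of $\Sp(1)$, whose fixed vectors in the tangent space $\operatorname{Im}\mathbb H\oplus\mathbb H$ form the first summand. Hence
\begin{equation}\label{centralizer}
\X(T)^{\Sp(2)}=\mathfrak a .
\end{equation}

Choose a finitely presented dense subgroup $\Lambda\subset\Sp(2)=\operatorname{Spin}(5)$ with Kazhdan's property (T). A standard example is the preimage of the special orthogonal group of the form $x_1^2+x_2^2+x_3^2+\sqrt2\,(x_4^2+x_5^2)$ over $\mathbb Z[\sqrt2]$. That group is dense in $\operatorname{SO}(5)$, and Galois conjugation makes it a cocompact lattice in $\operatorname{SO}(3,2)$; see \cite{BHV,GZ}.

Put $\Gamma=\Lambda\times\Gamma_1$. We keep the notation $r_t$ for the resulting actions of $\Gamma$ on $T$.

\begin{theorem}\label{thm-action}
The actions $r_t$, $|t|<1$, of the finitely presented group $\Gamma$ on the compact manifold $T$ form a smooth family. The action $r_0$ is real-analytic and satisfies $H^1(\Gamma;\X(T))=0$. No two of the actions $r_t$, $0\le t<1$, are topologically conjugate.
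\end{theorem}

\begin{proof}
Smoothness and analyticity are clear from the formulas.

Let $c:\Gamma\to\X(T)$ be a cocycle for $r_0$. We first make it vanish on $\Lambda$, in the spirit of \cite{LZ}. The group $\Sp(2)$ acts on $T$ by isometries, hence orthogonally on the Sobolev space of vector fields of each order $k$. Property (T) implies that $H^1(\Lambda;-)$ vanishes for all orthogonal representations on Hilbert spaces \cite[Theorem 2.12.4]{BHV}. So $c|_\Lambda$ is the coboundary of a vector field $\xi_k$ of Sobolev class $k$. Since $\Lambda$ is dense, $\xi_k$ is unique if we require its average over $\Sp(2)$ to be zero. It is then independent of $k$, hence smooth.

We may thus assume that $c|_\Lambda=0$. For $\lambda\in\Lambda$ and $\gamma\in\Gamma_1$ we get
\[ \lambda\cdot c(\gamma)=c(\lambda\gamma)=c(\gamma\lambda)=c(\gamma).\]
By density and (\ref{centralizer}), $c|_{\Gamma_1}$ takes values in $\mathfrak a$. By Lemma \ref{lem-H1}, it is the coboundary of an element of $\mathfrak a$. This element is fixed by $\Lambda$, so its coboundary equals $c$ on all of $\Gamma$.

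To distinguish the actions, we attach a number to any homeomorphism $\gamma$ of a manifold. Consider the angles $\alpha\in[0,\pi]$, with $\alpha/\pi$ irrational, such that $\gamma$ has an invariant embedded circle on which it is conjugate to the rotation through $\alpha$. Let $\rot(\gamma)$ be the supremum of these angles, or $0$ if there are none. This is an invariant of topological conjugacy.

The generator $[f]$ acts under $r_t$ by
\begin{equation}\label{f-action}
(b,z)\mapsto\big(b,\,z\,e^{-\qi\arctan f_t(b)}\big).
\end{equation}
A circle on which this map is conjugate to an irrational rotation is an orbit closure. So it is a circle $\{b\}\times z\,e^{\qi\R}$, and the angle is $\arctan f_t(b)$. By Proposition \ref{prop-system}, $\rot(r_t([f]))$ equals $\arctan e^{-1/t^2}$ for $t\neq0$, and $0$ for $t=0$. This function of $t$ is injective on $[0,1)$.
\end{proof}

\subsection{Foliations}
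Recall that a foliation $\F$ is a Lie algebroid with injective anchor, and that $\de{H}^2(\F)\cong H^1(\F;\nu)$, where $\nu$ is the normal bundle with the Bott connection \cite[Proposition 4]{CM}.

\begin{theorem}\label{thm-foliation}
On some compact manifold of dimension $13$ there is a smooth family of foliations $\F_t$, $|t|<1$, of codimension $9$, such that:
\begin{enumerate}
\item[(i)] $\F_0$ is real-analytic, and $\de{H}^2(\F_0)=0$.
\item[(ii)] For each $t_0$, there are at most countably many $t$ for which $\F_t$ is homeomorphic to $\F_{t_0}$.
\end{enumerate}
In particular, the Lie algebroid $\F_0$ is neither rigid nor deformation-rigid.
\end{theorem}

\begin{proof}
Since $\Gamma$ is finitely presented, it is the fundamental group of a compact connected $4$-manifold $L$. We give $L$ a real-analytic structure. Let $\widetilde L$ be its universal cover, and put $M_t=(\widetilde L\times T)/\Gamma$, where $\Gamma$ acts on $T$ by $r_t$. The slices $\widetilde L\times\{\text{point}\}$ define a foliation $\F_t$ of $M_t$, which is analytic for $t=0$. The $M_t$ are the fibers of a proper submersion onto $(-1,1)$. By Ehresmann's theorem we can view the $\F_t$ as a smooth family of foliations of $M_0$. By \cite[Remark 1]{CM}, they then define a deformation of the Lie algebroid $\F_0$.

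A cocycle in $C^1(\F_0;\nu)$ is a closed $\Gamma$-equivariant $1$-form on $\widetilde L$ with values in $\X(T)$. Since $\widetilde L$ is simply connected, it equals $d\xi$ for a smooth map $\xi:\widetilde L\to\X(T)$. For each $\gamma\in\Gamma$, the map $\gamma\cdot\xi-\xi$ is constant, and these constants form a cocycle $\Gamma\to\X(T)$. By Theorem \ref{thm-action}, we can subtract a constant from $\xi$ to make it equivariant. It then defines a section of $\nu$, which is a primitive of the given cocycle. This proves (i).

For (ii), note that the universal cover of $M_t$ is $\widetilde L\times\R^2\times S^7$, and that the leaf space of the lifted foliation is $\R^2\times S^7$. The countable group of deck transformations acts on this leaf space. Let $\mathcal R_t\subset[0,\pi]$ be the set of values of $\rot$ on its elements. This countable set depends only on the homeomorphism type of $\F_t$.

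One of the deck transformations acts by formula (\ref{f-action}), with $b\in\R^2$. Hence $\arctan e^{-1/t^2}\in\mathcal R_t$ for $t\ne0$. If $\F_t$ is homeomorphic to $\F_{t_0}$, this number lies in $\mathcal R_{t_0}$, which leaves only countably many values of $t$. This proves (ii).

Finally, an isomorphism of Lie algebroids $\F_t\cong\F_0$ covers a diffeomorphism which maps leaves to leaves. By (ii), there are arbitrarily small $t$ for which no such isomorphism exists.
\end{proof}

\subsection{Questions}
Two questions remain open. The first is whether a family $(A_t)$ over a compact manifold must be trivial if $\de{H}^2(A_t)=0$ for \emph{every} $t$; our construction gives this vanishing only at $t=0$. The second is whether $H^1(\F;\nu)=0$ implies rigidity for Riemannian foliations of compact manifolds, such as those of \cite{GZ}. Our example relies on the hyperbolic fixed points of $\varphi$, and so it says nothing about that case.

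\end{document}
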